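\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cp}{\mathbb{C}_+}
\newcommand{\eps}{\epsilon}

\title[Linear statistics at critical regularity]{Linear eigenvalue statistics at the critical regularity $H^{1/2}$, without independence or invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

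\begin{abstract}
Let $H$ be an $n\times n$ real symmetric or complex Hermitian random matrix with density $e^{-nV}$. We assume that the Hessian of $V$ is bounded and that $H$ satisfies a Poincar\'e inequality, but no independence, invariance or other structure. We prove that, in the bulk of the limiting spectrum, the variance of a linear eigenvalue statistic is at most a constant times the squared $H^{1/2}$ norm of the test function. The exponent $1/2$ is optimal for every ensemble in the class. Consequently any CLT for smooth test functions extends to all $H^{1/2}$ functions supported in the bulk. This gives the bulk form of Johansson's conjecture for smooth Wigner matrices and for weakly coupled convex multi-matrix models. For the whole class we also prove the mesoscopic CLT for $H^{1/2}$ test functions on all scales, and the CLT for the eigenvalue counting function.
\end{abstract}
\maketitle

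\section{Introduction}
This paper studies how rough a real test function $\varphi$ may be if the linear statistic
\[\N_n[\varphi]=\sum_{j=1}^n\varphi(\lambda_j),\qquad \N_n^\circ[\varphi]=\N_n[\varphi]-\E\N_n[\varphi],\]
is to have fluctuations of order one. Here the $\lambda_j$ are the eigenvalues of a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) random matrix. For the Gaussian ensembles, and $\varphi$ supported inside the spectrum, the limiting variance is comparable to
\[[\varphi]^2_{1/2}=\iint_{\R^2}\Big(\frac{\varphi(x)-\varphi(y)}{x-y}\Big)^2\dd x\dd y=\int_\R|\xi||\widehat\varphi(\xi)|^2\dd\xi .\]
K. Johansson \cite{J1} conjectured that finiteness of the limiting variance is the only condition that the central limit theorem requires. In the bulk, this means $\varphi\in H^{1/2}(\R)$.

For Wigner matrices, A. Lytova and L. Pastur \cite{LP} proved the CLT with five derivatives, and M. Shcherbina \cite{Sh} proved it in $H^{3/2+\eps}$. P. Sosoe and P. Wong \cite{SW} reached $H^{1+\eps}$. In the bulk they obtained $H^{1/2}\cap L^\infty$ for the GUE, and $H^{1/2+\eps}$ for Gaussian convolutions with five matching moments. They expected the necessary decorrelation of distant eigenvalues to hold far more generally. P. Kopel \cite{Ko} settled the GUE case, and A. Zhang \cite{Zh} has recently given an almost optimal result for Gaussian $\beta$-ensembles. B. Landon and P. Sosoe \cite{LS} proved the bulk CLT in $H^{1/2+\eps}$ for Wigner matrices with smooth entries, and left the endpoint open.

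These works use independent entries or an explicit eigenvalue density. Without such structure the standard tool is concentration of measure, as in the work of A. Guionnet and O. Zeitouni \cite{GZ}: a Poincar\'e inequality bounds the variance by $C\|\varphi'\|_\infty^2$. We show that half of this derivative can be removed as soon as the logarithm of the density has a bounded Hessian.

Let $\mathcal H_n$ be the space of real symmetric or complex Hermitian $n\times n$ matrices, with inner product $\langle A,B\rangle=\Tr AB$ and norm $\|\cdot\|_F$. We consider random matrices $H\in\mathcal H_n$ with the following properties, where $K$ does not depend on $n$.
\begin{itemize}
\item[(H1)] $H$ has a density $e^{-nV}$, where $V=V_n\in C^2(\mathcal H_n)$ and $-K\le\nabla^2V\le K$.
\item[(H2)] $\Var F(H)\le \frac Kn\E\|\nabla F(H)\|_F^2$ for all locally Lipschitz $F$.
\item[(H3)] The measures $\frac1n\E\sum_j\delta_{\lambda_j}$ converge weakly to a probability measure $\nu$.
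\end{itemize}
Conditions (H1) and (H2) hold whenever $K^{-1}\le\nabla^2V\le K$. They hold for Wigner matrices whose real coordinates are independent, with densities $e^{-v}$ such that $v''$ is bounded and a Poincar\'e inequality holds. They survive the addition of an arbitrary deterministic matrix, and any linear map of $\mathcal H_n$ which is bounded with bounded inverse. Thus variance profiles and correlated entries are allowed.

Let $m_\nu(z)=\int(x-z)^{-1}\nu(\mathrm dx)$. We call $x_0\in\R$ a \emph{bulk point} if $m_\nu(x_0+i\eta)$ converges, as $\eta\downarrow0$, to a point of the open upper half-plane $\Cp$. (Integration by parts shows that $\nu$ has finite free Fisher information. It is therefore absolutely continuous, see \cite[Ch.~8]{MS}, and $\nu$-almost every point is a bulk point. We will not need this fact.)

\begin{theorem}\label{thm1}
Assume \textup{(H1)--(H3)}. There is an open set $U\subset\R$ containing all bulk points with the following property. For each compact $I\subset U$ there is a constant $C$ such that
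\[\Var(\N_n[\varphi])\le C\|\varphi\|^2_{H^{1/2}(\R)}\]
for all $n$ and all $\varphi\in H^{1/2}(\R)$ supported in $I$.
\end{theorem}

The test function may be unbounded and may depend on $n$. The eigenvalues have densities, so it need only be defined almost everywhere. The Poincar\'e inequality alone would not suffice. Indeed, if $\xi$ is standard normal, then $H=\operatorname{diag}((j+\xi)/n)$ satisfies (H2) and (H3). For a bump function $\chi$ supported in $(0,1)$, the function $n^{-1/2}\chi(x)\sin(2\pi nx)$ is bounded in $H^{1/2}$, but its linear statistic has variance of order $n$.

On small scales the fluctuations are the same for the whole class.

\begin{theorem}\label{thm2}
Assume \textup{(H1)--(H3)}, and let $x_0$ be a bulk point.
\begin{itemize}
\item[(a)] Let $\eta_n\to0$ and $n\eta_n\to\infty$, and let $\varphi\in H^{1/2}(\R)$ have compact support. Then $\N^\circ_n[\varphi((\cdot-x_0)/\eta_n)]$ converges in distribution to a centred normal variable of variance $[\varphi]_{1/2}^2/(2\beta\pi^2)$.
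\item[(b)] The number of eigenvalues below $x_0$ has variance $(\frac1{\beta\pi^2}+o(1))\log n$. After centring and division by its standard deviation, it converges to a standard normal variable.
\end{itemize}
\end{theorem}

Part (b) extends the theorem of O. Costin and J. Lebowitz \cite{CL}. For Wigner matrices, see \cite{LS2} for (b), and \cite{HK} for (a) with smoother test functions. By (a) and scaling, the exponent $1/2$ in Theorem \ref{thm1} cannot be lowered for any ensemble in the class.

On the global scale, our hypotheses do not even force $\Tr H$ to be asymptotically normal. The next result says that smooth test functions are the only obstruction.

\begin{theorem}\label{thm3}
Let $H$ be one of the following.
\begin{itemize}
\item[(a)] A matrix satisfying \textup{(H1)--(H3)}, such that $\N_n^\circ[\psi]$ has a centred normal limit for every $\psi\in C_c^\infty(\R)$.
\item[(b)] The matrix $X_1$ in the model of $k$ complex Hermitian matrices with density proportional to $\exp(-n\Tr(\frac12\sum X_i^2+tP(X_1,\dots,X_k)))$. Here $P$ is a self-adjoint noncommutative polynomial, $\Tr(P+\kappa\sum X_i^2)$ is convex for some $\kappa$ and all $n$, and $0\le t\le t_0(P)$.
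\end{itemize}
Then there is an open set $U$ containing all bulk points such that the following holds. Let $\varphi$ be the sum of a function in $C_c^1(\R)$ and a function in $H^{1/2}(\R)$ with compact support in $U$. Then $\N_n^\circ[\varphi]$ converges in distribution to a centred normal variable. Its variance is the limit of the limiting variances of the mollifications of $\varphi$.
\end{theorem}

For the Wigner matrices described above, the assumption in (a) is the classical CLT \cite{LP,Sh}, and we obtain the case $\eps=0$ of the result of \cite{LS}. In (b), the CLT for polynomial test functions is due to A. Guionnet and E. Maurel-Segala \cite{GM}. We do not treat rough test functions at the spectral edges.

We now describe the proof. R. Eldan's stochastic localization \cite{El,EM} realizes $H$ as the endpoint of a matrix martingale. When a time $s$ remains, this martingale has the covariance of a matrix Brownian motion up to a relative error $O(s)$. The error changes the \emph{mean} of a linear statistic by a large amount. The main point is that it contributes little to the \emph{variance}, which we prove by applying (H2) to the error term itself. Frequencies of $\varphi$ below $n^{3/5}$ are then handled by the method of characteristics, in the spirit of \cite{HL,vSW,Bo}.

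For higher frequencies we follow the exact Gaussian smoothing of the resolvent. We use an integral representation of the kind introduced by E. Br\'ezin and S. Hikami \cite{BH} and analysed in \cite{J2,SW}. The smoothed resolvent contains a term which oscillates on the scale of the eigenvalue spacing, and we can follow it only up to a time slightly below $n^{-1/2}$. At that time it is still slightly too large. We remove it by using the Gaussian fluctuations of its phase, a mechanism which appears in \cite{BEYY,LS}. No local law or universality theorem is used as an input.

\section{Reduction by Poisson integrals}
We write $Z^\circ=Z-\E Z$, and $\|Z\|_p$ for the norm in $L^p(\Pb)$. For matrices, and for operators on $\mathcal H_n$, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ the Hilbert--Schmidt norm. The trace of an operator on $\mathcal H_n$ is $\tr$. The inner product is extended bilinearly to complex matrices. For $A\in\mathcal H_n$ put
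\[G_\zeta=(A-\zeta)^{-1},\qquad p_\zeta=\det(A-\zeta),\qquad\text{and let } r=2/\beta\in\{1,2\}.\]
Any orthonormal basis $(E_\alpha)$ of $\mathcal H_n$ satisfies
\begin{equation}\label{eq:basis}
r\sum_\alpha(E_\alpha)_{ab}(E_\alpha)_{cd}=\delta_{ad}\delta_{bc}+(r-1)\delta_{ac}\delta_{bd}.
\end{equation}
An event has \emph{overwhelming probability} if its complement has probability $O(n^{-k})$ for all $k$, uniformly in the parameters.

Fix a bulk point $x_0$, and let $w=m_\nu(x_0+i0)$ and $\rho=\Im w>0$. We choose three constants in order: $L$ large in terms of $w$, then $0<\eps\le\min(\rho/64,1/(100L))$, then $T$ small. Unless otherwise stated, constants $C,c$ may depend on these and on $K$, and $n$ is large. Put
\[J=[x_0-T,x_0+T],\qquad D=\{z=x+i\eta:\ x\in J,\ 0<\eta\le T\}.\]

\begin{proposition}\label{prop:main}
For every bounded measurable $h:D\to\mathbb C$,
\begin{equation}\label{eq:main}
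\Big\|\Big(\int_Dh(z)\Tr G_z(H)\dd^2z\Big)^\circ\Big\|_2\le C\|h\|_{L^2}.
\end{equation}
\end{proposition}

We first record a crude bound on the eigenvalue densities. Let $\partial$ be the derivative in the direction of the identity matrix, and let $F$ be the primitive of $f\in C_c(\R)$. Two integrations by parts give
\[\E f(\lambda_j)=n\E[F(\lambda_j)\partial V]\le\|f\|_{L^1}(n\E\partial^2V)^{1/2}\le\sqrt K\,n\|f\|_{L^1}.\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:crude}
\|\N_n[\psi]\|_2\le Cn^{3/2}\|\psi\|_{L^2}.
\end{equation}
Convolution with $(x-i\eta)^{-1}$ has norm $2\pi$ on $L^2(\R)$. So the function $\lambda\mapsto\int_{\eta\le n^{-3}}h(z)(\lambda-z)^{-1}\dd^2z$ has $L^2$ norm at most $Cn^{-3/2}\|h\|_{L^2}$, and \eqref{eq:crude} disposes of the region $\eta\le n^{-3}$ in \eqref{eq:main}. The regions $\eta\ge n^{-3/5}$ and $n^{-3}\le\eta\le n^{-3/5}$ are treated in Sections \ref{sec:low} and \ref{sec:high}.

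\begin{proof}[Proof of Theorem \ref{thm1}, given Proposition \ref{prop:main}]
Let $U$ be the union of the intervals $J'=(x_0-T/2,x_0+T/2)$ over all bulk points. By a partition of unity and \eqref{eq:crude}, we may assume that $\varphi\in C_c^\infty(J')$ and that $n$ is large. Let $P_\eta$ be the Poisson kernel. Let $\chi$ be a smooth cutoff, even in $\eta$, supported in $J\times[-T,T]$ and equal to $1$ on $J'\times\{0\}$. Put $\tilde\varphi(z)=\chi(z)(P_{|\eta|}*\varphi)(x)$ and $h=\frac2\pi\bar\partial\tilde\varphi$. The Cauchy--Pompeiu formula and Plancherel's theorem give
\begin{equation}\label{eq:rep}
\varphi(\lambda)=\Re\int_D\frac{h(z)}{\lambda-z}\dd^2z,\qquad\|h\|_{L^2}\le C\|\varphi\|_{H^{1/2}}.
\end{equation}
Now apply \eqref{eq:main}.
\end{proof}

\section{Stochastic localization}
Let $B_s$ be a standard Brownian motion in $\mathcal H_n$, independent of $H$. For $0\le s\le T$ put
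\[\tau=s/n,\qquad Y_s=H+\sqrt{r/n}\,B_s,\qquad H_s=\E[H\mid Y_s].\]
Conditioning on $Y_s$ is the same as conditioning on $(Y_t)_{t\ge s}$. Hence $H_s$ is a continuous martingale as $s$ \emph{decreases}, and it ends at $H_0=H$. All our It\^o integrals are taken in the direction of decreasing time.

For $s>0$, $H_s$ is a smooth function of $Y_s$. Its derivative is the symmetric operator $\Gamma_s=(r\tau)^{-1}\Cov(H\mid Y_s)$. Quadratic variation is unchanged by time reversal, so the bracket of $H_s$ is $\frac rn\Gamma_s^2\dd s$. Put
\[\K_s=\Gamma_s^2-1,\qquad\D_sF=\frac r{2n}\tr\big(\K_s\nabla^2F(H_s)\big).\]
For $\sigma<\sigma'$, It\^o's formula reads
\begin{equation}\label{eq:ito}
F_\sigma(H_\sigma)=F_{\sigma'}(H_{\sigma'})+\int_\sigma^{\sigma'}\langle\nabla F_s,\mathrm dH_s\rangle+\int_\sigma^{\sigma'}\Big(-\partial_s+\frac r{2n}\Delta+\D_s\Big)F_s\dd s .
\end{equation}

\begin{lemma}\label{lem:K}
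Regard $\K_s$ as a function of $Y_s$. For all $E\in\mathcal H_n$ with $\|E\|_F=1$,
\[\|\K_s\|\le Cs,\qquad\|\partial_E\K_s\|_F\le C\sqrt{ns},\]
where $C$ depends only on $K$.
\end{lemma}
\begin{proof}
The conditional density of $H$ is proportional to $\exp(-nV(A)-\|A-Y_s\|_F^2/2r\tau)$. The Hessian of its potential lies between $(1\pm rKs)/r\tau$. The Cram\'er--Rao and Brascamp--Lieb inequalities give $(1+rKs)^{-1}\le\Gamma_s\le(1-rKs)^{-1}$, and a conditional Poincar\'e inequality with constant $C\tau$.

Let $\mathcal T$ be a symmetric operator and $q=\langle H-H_s,\mathcal T(H-H_s)\rangle$. With all covariances conditional on $Y_s$,
\[\tr(\mathcal T\partial_E\Gamma_s)=(r\tau)^{-2}\Cov(\langle E,H\rangle,q)=-\frac n{r\tau}\Cov(\partial_EV(H),q).\]
The second equality is an integration by parts; it uses that the gradient of $q$ in $H$ has conditional mean zero. By the Poincar\'e inequality, $\partial_EV$ and $q$ have conditional variances at most $C\tau$ and $C\tau^2\|\mathcal T\|_F^2$. So $\|\partial_E\Gamma_s\|_F\le Cn\sqrt\tau$.
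\end{proof}

The law of $Y_s$ satisfies a Poincar\'e inequality with constant $C/n$. This implies the corresponding $L^p$ inequalities for $p\ge2$, and exponential concentration of Lipschitz functions (see \cite{BGL}). By the chain rule and Lemma \ref{lem:K},
\begin{align}
\|F(H_s)^\circ\|_p&\le C_p\big\|n^{-1/2}\|\nabla F\|_F\big\|_p,\label{eq:P1}\\
\|(\D_sF)^\circ\|_p&\le C_p\Big\|n^{-1/2}\|\D_s\nabla F\|_F+\frac{\sqrt s}n\|\nabla^2F\|_F\Big\|_p.\label{eq:P2}
\end{align}
Here derivatives are evaluated at $H_s$, and $\D_s$ acts entrywise on matrices.

Diagonalize $\K_s=\sum\kappa_\alpha E_\alpha\otimes E_\alpha$, and put $\Sc[M]=\frac rn\sum\kappa_\alpha E_\alpha ME_\alpha$. Then
\[\D_sG=G\Sc[G]G,\qquad \D_s\log p_\zeta=-\tfrac12\Tr G_\zeta\Sc[G_\zeta].\]
Let $M$ be a function of $H_s$. By \eqref{eq:basis}, $\sum E_\alpha|M|E_\alpha\le\Tr|M|$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:S}
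\|\Sc[M]\|\le Cs\cdot\tfrac1n\Tr|M|.
\end{equation}

We will also use the following standard form of the martingale CLT. Let $M$ be the terminal value of a real continuous martingale started at $0$, with bracket $[M]$. Let $Z$ be measurable at the starting time, with $|Z|\le1$, and let $q\ge0$ be a constant. Then
\begin{equation}\label{eq:mclt}
|\E Ze^{iM}-e^{-q/2}\E Z|\le3\|[M]-q\|_1.
\end{equation}
To see this, stop the martingale when its bracket reaches $q+1$, and use the exponential martingale $e^{iM+[M]/2}$.

\section{A local law along the martingale}
Let $g_s(\zeta)=\frac1n\Tr G_\zeta(H_s)$ and $m_s=\E g_s$. Primes denote derivatives in $\zeta$. By \eqref{eq:basis} and \eqref{eq:S},
\begin{equation}\label{eq:burgers}
\Big(\frac r{2n}\Delta+\D_s\Big)g=gg'+e,\quad e=\D_sg+\frac{r-1}{2n}g'',\quad|e|\le Cs\Big(\frac{\Im g}{\Im\zeta}\Big)^{3/2}+\frac{\Im g}{n(\Im\zeta)^2}.
\end{equation}
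For $x\in J$ define a space-time cone and a random scale by
\begin{align*}
\Omega_x(L)&=\{(s,\zeta)\in[0,T]\times\Cp:\ |\Re\zeta-x|\le L\Im\zeta,\ \ s/L\le\Im\zeta\le L(T+s)\},\\
\delta_x&=\inf\{\delta\ge1/n:\ |g_s(\zeta)-w|\le\eps\text{ for all }(s,\zeta)\in\Omega_x(L)\text{ with }\Im\zeta\ge\delta\}.
\end{align*}
Since $T$ is small, $\delta_x\le1$. Since $L$ is large, a curve $(s,z_s)$ with $|\dot z_s-w|\le\rho/2$ cannot leave any of $\Omega_x(L)$, $\Omega_x(L/4)$, $\Omega_x(L/16)$ as $s$ increases to $T$. The disc of radius $\Im\zeta/2$ about a point of $\Omega_x(L/4)$ lies in $\Omega_x(L)$, and likewise for $L/16$ and $L/4$.

\begin{proposition}\label{prop:ll}
Uniformly in $x\in J$ and $t\ge0$, we have $\Pb(n\delta_x>t)\le Ce^{-ct^{3/2}}+Ce^{-cn}$.
\end{proposition}
\begin{proof}
\emph{Step 1: time $T$.} We claim that, locally uniformly in $\zeta\in\Cp$,
\begin{equation}\label{eq:top}
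m_T(x_0+T\zeta)\to w\quad\text{as }n\to\infty\text{ and then }T\to0.
\end{equation}
By (H3) and Vitali's theorem, this holds with $m_0$ in place of $m_T$. By \eqref{eq:ito}, \eqref{eq:P1} and \eqref{eq:burgers}, at heights $\Im\zeta\ge T$,
\[|\partial_sm_s+m_sm_s'|\le Cs(\Im m_s/\Im\zeta)^{3/2}+o(1)\qquad(n\to\infty).\]
Solve $\dot z_s=m_s(z_s)$ from $z_0=x_0+T\zeta$, where $|\zeta-2i|\le1$. By a continuity argument, $m_s(z_s)$ changes by $O(\sqrt T)+o(1)$ on $[0,T]$. So $m_T(x_0+T(\zeta+w+o(1)))\to w$. The functions $m_T(x_0+T\,\cdot)$ map $\Cp$ to itself, and hence form a normal family. Every limit point equals $w$ on a disc, and therefore everywhere. This proves \eqref{eq:top}.

The function $g_T(\zeta)$ is $Cn^{-1/2}$-Lipschitz in $Y_T$. By concentration on a finite net, for small $T$ we have $|g_T-w|\le\eps/2$ on the slice $s=T$ of $\Omega_x(L)$, with probability at least $1-Ce^{-cn}$.

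\emph{Step 2: the noise.} In this step and the next, constants are independent of $T$. For dyadic $a\le2LT$ let $Q_a=\{a\le\Im\zeta\le2a,\ |\Re\zeta-x|\le L\Im\zeta\}$, and
\[M^a_s(\zeta)=\int_s^{\min(T,2La)}\mathbf 1\{\Im g_t(x+ia)\le C_0\}\,\langle\nabla g_t(\zeta),\mathrm dH_t\rangle .\]
By Harnack's inequality we can choose $C_0$ so that the indicator is $1$ whenever $|g_t-w|\le\eps$ at some point of $Q_a$. We have $\|\nabla g\|_F^2\le\Im g/(n(\Im\zeta)^3)$. By Harnack's inequality again, $M^a(\zeta)$ has bracket at most $C(na)^{-2}$ for $\zeta$ within $a/2$ of $Q_a$. Hence $\E\exp(c(na)^2\sup_s|M_s^a(\zeta)|^2)\le C$. Since $M^a$ is holomorphic in $\zeta$, Cauchy's formula and Jensen's inequality show that
\begin{equation}\label{eq:noise}
\sup_s\sup_{Q_a}\big(|M_s^a|+a|(M_s^a)'|\big)\le(na)^{-1/4}
\end{equation}
with probability at least $1-C\exp(-c(na)^{3/2})$.

\emph{Step 3: propagation.} Let $\delta=t/n$, with $t$ larger than a constant. Suppose that the event of Step 1 holds, and that \eqref{eq:noise} holds for all $a\ge\delta/2$. Suppose that $|g_\sigma(\zeta)-w|\ge\eps$ at some $(\sigma,\zeta)\in\Omega_x(L)$ with $\Im\zeta\ge\delta$, and take $\sigma$ maximal. The solution of $\dot z_s=g_s(z_s)$, $z_\sigma=\zeta$, stays in $\Omega_x(L)$ and satisfies $|g_s(z_s)-w|\le\eps$ on $[\sigma,T]$. It spends a time at most $2a/\rho$ in each $Q_a$.

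During that time the indicator in $M^a$ equals $1$. By \eqref{eq:ito} and \eqref{eq:burgers}, $\partial_s(g-M^a)=-gg'-e$, and so
\[\frac{\mathrm d}{\mathrm ds}(g_s-M_s^a)(z_s)=-g_s\,(M_s^a)'-e.\]
Thus $g_s(z_s)$ changes by at most $C(na)^{-1/4}+C\sqrt a$ in $Q_a$. The total change is at most $Ct^{-1/4}+C\sqrt T<\eps/2$, which contradicts Step 1. Hence $\delta_x\le\delta$.
\end{proof}

In particular, all moments of $n\delta_x$ are bounded. Let $|\Re\zeta-x|\le L\Im\zeta$ and $y=\Im\zeta\ge s/L$. Then
\begin{equation}\label{eq:apriori}
|g_s(\zeta)|+\frac yn\Tr|G_\zeta|^2\le C\Big(1+\frac{\delta_x}y\Big),\qquad\frac1n\Tr|G_\zeta|\le C\Big(1+\frac{\delta_x}y\Big)\log\Big(2+\frac1y\Big).
\end{equation}
For $y\ge\delta_x$, the first bound follows from the definition of $\delta_x$, or from $|g|\le1/y$ if $y\ge LT$. For smaller $y$, integrate $|g'|\le|g|/y$ vertically. The second bound follows from the first by counting eigenvalues in dyadic intervals around $x$.

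By Proposition \ref{prop:ll}, \eqref{eq:apriori} and Cauchy's estimate, there is $C_1$ such that
\begin{equation}\label{eq:mean}
|m_s(\zeta)-w|\le2\eps,\quad|m_s'(\zeta)|\le4\eps/\Im\zeta\qquad\text{on }\Omega_x(L/4)\cap\{\Im\zeta\ge C_1/n\}.
\end{equation}
A \emph{mean characteristic} is a solution of $\dot z_s=m_s(z_s)$ started in this set. It is deterministic, and $y_s=\Im z_s$ satisfies $\rho/2\le\dot y_s\le2\rho$. Put $X_s=n g_s(z_s)^\circ$. By \eqref{eq:ito} and \eqref{eq:burgers},
\begin{equation}\label{eq:X}
X_\sigma=X_T-\int_\sigma^T\langle G_{z_s}^2,\mathrm dH_s\rangle+\int_\sigma^T\Big(g_s'X_s+\frac{r-1}2g_s''+\D_s\Tr G_{z_s}\Big)^\circ\dd s.
\end{equation}

To estimate the last term, apply \eqref{eq:P2} to $\log p_\zeta$. Its gradient is $G_\zeta$, and its Hessian has Hilbert--Schmidt norm at most $\Tr|G_\zeta|^2$. By \eqref{eq:S} and \eqref{eq:apriori}, the result is at most $Csy^{-3/2}\log(1/y)+C\sqrt s/y$ on $\Omega_x(L)\cap\{y\ge1/n\}$. With Cauchy's estimate, we obtain on the set in \eqref{eq:mean}
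\begin{equation}\label{eq:Dpoint}
\|(\D_s\log p_\zeta)^\circ\|_p\le C_py^{-2/3},\qquad\|(\D_s\Tr G_\zeta)^\circ\|_p\le C_py^{-5/3}.
\end{equation}

\begin{lemma}\label{lem:X}
Let $(\sigma,\zeta)\in\Omega_x(L/16)$ and $\Im\zeta\ge2C_1/n$. For $k=0,1,2$ and $p\ge2$,
\[\|g_\sigma^{(k)}(\zeta)^\circ\|_p\le C_p\,n^{-1}(\Im\zeta)^{-1-k}.\]
\end{lemma}
\begin{proof}
By Cauchy's estimate, it is enough to bound $\Xi=\sup_sy_s\|X_s\|_p$ along every mean characteristic. We estimate the terms of \eqref{eq:X} in $L^p$. The first is $O(1)$ by \eqref{eq:P1}. The stochastic integral is $O(1/y_\sigma)$ by the Burkholder--Davis--Gundy inequality and \eqref{eq:apriori}. The terms with $g''$ and $\D_s$ are $O(1/y_\sigma)$ by \eqref{eq:apriori} and \eqref{eq:Dpoint}.

If $\delta_x\le y_s/2$, then $|g_s'|\le2\eps/y_s$. Otherwise \eqref{eq:apriori} gives $|g_s'X_s|\le Cn\delta_x^2y_s^{-3}\le C(n\delta_x)^2y_s^{-2}$. Therefore
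\[\|X_\sigma\|_p\le\frac{C_p}{y_\sigma}+\int_\sigma^T\frac{4\eps}{y_s}\|X_s\|_p\dd s\le\frac1{y_\sigma}\Big(C_p+\frac{8\eps}\rho\Xi\Big).\]
Since $8\eps/\rho\le1/8$, the claim follows.
\end{proof}

Finally we consider the phase $\Theta_s(\zeta)=\Im\Tr\log(H_s-\zeta)$, with arguments in $(-\pi,0)$.

\begin{lemma}\label{lem:phase}
Let $z_s$ be the mean characteristic started at a point $(\sigma,\zeta)$ as in Lemma \ref{lem:X}. Let $\sigma<\sigma'\le T$ and $M=\int_\sigma^{\sigma'}\langle\Im G_{z_s},\mathrm dH_s\rangle$. There is a constant $q$ with $|\beta q/\log(y_{\sigma'}/y_\sigma)-1|\le8\eps/\rho$ such that
\[\|\Theta_\sigma(z_\sigma)^\circ-\Theta_{\sigma'}(z_{\sigma'})^\circ-M\|_2+\|[M]-q\|_1\le C\big((ny_\sigma)^{-1}+y_{\sigma'}^{1/3}\big).\]
\end{lemma}
\begin{proof}
By \eqref{eq:basis},
\[\Big(-\partial_s+\frac r{2n}\Delta\Big)\log p_{z_s}=\frac n2m_s^2-\frac{X_s^2}{2n}-\frac{r-1}2g_s'.\]
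After centring, this has $L^2$ norm at most $C/(ny_s^2)$. Together with \eqref{eq:ito} and \eqref{eq:Dpoint}, this bounds the first term. Next,
\[[M]=\int_\sigma^{\sigma'}\frac rn\|\Gamma_s\Im G\|_F^2\dd s=\frac1\beta\int_\sigma^{\sigma'}(1+O(s))\Big(\frac{\Im g_s}{y_s}-\Re g_s'\Big)\dd s.\]
Define $q$ by omitting $O(s)$ and replacing $g_s$ by $m_s$. Now use Lemma \ref{lem:X}, \eqref{eq:mean} and $\dot y_s=\Im m_s$.
\end{proof}

\section{Variance bound for $H^{1/2}$: low frequencies}\label{sec:low}
The estimates above concern one spectral parameter at a time. To reach $H^{1/2}$ we need orthogonality between different parameters. We state it in a form that also covers the high frequencies. For $z=x+i\eta\in D$ and $0<s\le T$, put
\[\ell=s+\sqrt\tau,\quad\vartheta=\frac\ell s,\quad y=\eta+\ell,\quad d=\sqrt\tau+\min\Big(y,\frac\tau\eta\Big),\quad \mathsf L=\log\frac1s,\quad s_1=n^{-0.51}.\]
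Noise of duration $s$ smooths the spectrum on the scale $\ell$. Let $W=|H_s-x-iy|^{-1}$. We work in an eigenbasis of $H_s$, in which $W$ has diagonal entries $W_j$. Since $1+1/(n\ell)\le\vartheta$, \eqref{eq:apriori} gives
\begin{equation}\label{eq:W}
\tfrac1n\Tr W\le C(n\delta_x)\vartheta\mathsf L,\qquad\tfrac1n\Tr W^2\le C(n\delta_x)\vartheta/y.
\end{equation}

Consider deterministic functions $F_s(z;A)$, with $s$ in a subinterval of $(0,T]$ and $z$ in a subset of $D$. Suppose that their first three derivatives in $A$ are bounded by $n^C$. We call the family \emph{tame} if, for each $(s,z)$, there is a random variable $\Lambda$ with $\|\Lambda\|_4\le C$ such that the following hold at $A=H_s$ with overwhelming probability. We write $\Lambda'=(y/\eta)^{1/8}\Lambda$.
\begin{itemize}
\item[(T1)] $\nabla F$ is diagonal, with entries bounded by $\Lambda'W_j^2$.
\item[(T2)] $(\partial_E\nabla F)_{ij}=b_{ij}E_{ij}+\mathbf 1_{i=j}\sum_kb'_{ik}E_{kk}$, where $|b_{ij}|+|b'_{ij}|\le\Lambda'W_iW_j(W_i+W_j)$.
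\item[(T3)] $\D_s\nabla F=M_1+M_2+M_3$. The $j$th row of $M_1$ has Euclidean norm at most $\Lambda'\mathsf L\ell y^{-2}W_j$. The matrix $M_2$ satisfies $\|M_2\|_F\le\Lambda s\sqrt{\vartheta/n}\,y^{-7/2}$. The matrix $M_3$ is diagonal, with entries bounded by $\Lambda\mathsf L\, n\vartheta\ell\,d\,y^{-1}W_j^2$, and it vanishes if $s>s_1$.
\end{itemize}

\begin{lemma}\label{lem:tame}
For a tame family, the functions $F_s(A)=\int h(z)F_s(z;A)\dd^2z$ satisfy
\[\Big\|\int\langle\nabla F_s,\mathrm dH_s\rangle\Big\|_2+\int\|(\D_sF_s)^\circ\|_2\dd s\le C\|h\|_{L^2}.\]
\end{lemma}
\begin{proof}
We use the It\^o isometry for the first term and \eqref{eq:P2} for the second. The derivatives of $F_s$ are integrals over $z$. By Minkowski's inequality and the polynomial bounds, the exceptional events contribute $O(n^{-1})\|h\|_{L^2}$ to them, and we ignore these events.

We have $\int_D\eta^{-1/2}W_j^2\dd^2z\le C\ell^{-1/2}$. By the Cauchy--Schwarz inequality, (T1) and \eqref{eq:W},
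\[\frac1n\E\|\nabla F_s\|_F^2\le\frac C{\sqrt\ell}\E\int|h|^2\Lambda'^2\eta^{1/2}\,\frac{\Tr W^2}n\dd^2z\le C\int|h|^2\frac{\eta^{1/4}\,\vartheta}{\ell^{1/2}(\eta+\ell)^{3/4}}\dd^2z.\]
Now $\vartheta\dd s\le2\dd\ell$, and $\int_0^\infty\eta^{1/4}\ell^{-1/2}(\eta+\ell)^{-3/4}\dd\ell$ is a finite constant. This bounds the stochastic integral.

For the second term, fix $s$ and $\eta$. We have $\int_JW_j\dd x\le C\mathsf L$ and $\int_JW_j^2\dd x\le\pi/y$. So for any $a(x)\ge0$,
\begin{gather*}
\sum_j\Big(\int aW_j\dd x\Big)^2\le C\mathsf L\int a^2\Tr W\dd x,\qquad\sum_j\Big(\int aW_j^2\dd x\Big)^2\le\frac\pi y\int a^2\Tr W^2\dd x,\\
\sum_{i,j}\Big(\int aW_iW_j^2\dd x\Big)^2\le\frac\pi y\int a^2(\Tr W^2)^2\dd x.
\end{gather*}
We apply these to $M_1$, $M_3$ and (T2) respectively, with $a=\Lambda'|h|$ or $\Lambda|h|$. To $M_2$ we apply the triangle inequality. Take expectations, use \eqref{eq:W}, and integrate in $\eta$ by Minkowski's inequality. Then \eqref{eq:P2} bounds $\|(\D_sF_s)^\circ\|_2$ by
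\[C\int\|h(\cdot+i\eta)\|_{L^2(J)}\Big\{\Big(\frac y\eta\Big)^{1/8}\Big(\frac{\mathsf L^2\ell\sqrt\vartheta}{y^2}+\frac{\sqrt s\,\vartheta}{y^{3/2}}\Big)+\frac{s\sqrt\vartheta}{ny^{7/2}}+\frac{\mathsf Ln\vartheta^{3/2}\ell d}{y^2}\mathbf 1_{s\le s_1}\Big\}\dd\eta.\]
In $L^2(\mathrm d\eta)$, the norm of $(y/\eta)^{1/8}y^{-k}$ is at most $C\ell^{1/2-k}$ for $k\ge1$. The norm of $d/y^2$ is at most $C\sqrt\tau\,\ell^{-3/2}$. Since $\vartheta\sqrt n=\sqrt n+s^{-1/2}$, we find
\[\|(\D_sF_s)^\circ\|_2\le C\|h\|_{L^2}\Big(\frac{\mathsf L^2}{\sqrt s}+\frac{\sqrt s}{n\ell^{5/2}}+\mathsf L\sqrt n\,\mathbf 1_{s\le s_1}\Big).\]
All three terms have bounded integrals in $s$. For the middle one, the substitution $s=t/n$ gives $\int_0^\infty\sqrt t\,(t+\sqrt t)^{-5/2}\dd t<\infty$.
\end{proof}

The case $\sigma=0$ of the next proposition is \eqref{eq:main} for the region $\eta\ge n^{-3/5}$.

\begin{proposition}\label{prop:low}
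Let $\sigma\in\{0,s_1\}$, and let $h$ vanish where $\eta+\sigma<n^{-3/5}$. Let $\zeta(z)$ be deterministic and measurable, with $|\zeta(z)-z-\sigma w|\le2\eps\sigma$. Then
\[\Big\|\Big(\int_Dh(z)\Tr G_{\zeta(z)}(H_\sigma)\dd^2z\Big)^\circ\Big\|_2\le C\|h\|_{L^2}.\]
\end{proposition}
\begin{proof}
The mean characteristic $z_s$ started at $(\sigma,\zeta(z))$ lies in $\Omega_x(L/16)$, and $|z_s-z-sw|\le2\eps s$. Since $\eta+s\ge1/n$, we have $y_s\asymp\eta+s\asymp y$ and $|G_{z_s}|\le CW$. Put
\[I_s=\exp\int_\sigma^sm_t'(z_t)\dd t,\qquad F_s(z;A)=I_s\Tr G_{z_s}(A).\]
By \eqref{eq:mean}, $|I_s|\le(y_s/y_\sigma)^{1/8}$. With $G=G_{z_s}$,
\begin{gather*}
\nabla F=-I_sG^2,\qquad\partial_E\nabla F=I_s(GEG^2+G^2EG),\\
\D_s\nabla F=-I_s\big(G\Sc[G]G^2+G\Sc[G^2]G+G^2\Sc[G]G\big).
\end{gather*}
By \eqref{eq:S} and \eqref{eq:W}, $\|\Sc[G^b]\|\le C(n\delta_x)\mathsf L\ell y^{1-b}$. So the family is tame, with $\Lambda=Cn\delta_x$ and $M_2=M_3=0$.

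Apply \eqref{eq:ito} on $[\sigma,T]$, integrate against $h$, and centre. Lemma \ref{lem:tame} controls the stochastic integral and the $\D_s$ term. By \eqref{eq:P1}, the term at time $T$ is at most $C\int|h|\eta^{-1/8}\dd^2z\le C\|h\|_{L^2}$. The remaining drift is
\[I_s\Big((g_s'-m_s')X_s+\frac{r-1}2g_s''\Big)^\circ.\]
By Lemma \ref{lem:X}, its $L^2$ norm is at most $C|I_s|/(ny_s^3)$. Its total contribution is therefore at most
\[C\int\frac{|h(z)|}{n(\eta+\sigma)^2}\dd^2z\le Cn^{-1/10}\|h\|_{L^2}.\qedhere\]
\end{proof}

\section{Variance bound for $H^{1/2}$: high frequencies}\label{sec:high}
In this section and the next, $n^{-3}\le\eta\le n^{-3/5}$ and $s\le s_1$. Let $\mathsf P_sf(A)=\E f(A+\sqrt{r/n}\,B_s)$, and define the smoothed trace
\[\Phi_s(z;A)=(\mathsf P_s\Tr G_z)(A).\]
It solves $\partial_s\Phi_s=\frac r{2n}\Delta\Phi_s$, and its first three derivatives in $A$ are bounded by $n^C$. The following lemma is proved in Section \ref{sec:saddle}.

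\begin{lemma}\label{lem:saddle}
\textup{(i)} The family $\Phi_s(z;A)$ is tame.

\textup{(ii)} Let $s=s_1$. There are deterministic measurable functions $\zeta,c_1,c_2$ of $z$, with
\[|\zeta-z-sw|\le2\eps s,\qquad|c_1|\le C,\qquad|c_2|\le Cs^{-1}e^{-\rho n\eta},\]
such that $\mathcal R(z;A)=\Phi_s(z;A)-c_1\Tr G_\zeta-c_2\,p_{\bar\zeta}/p_\zeta$ has the following property. With overwhelming probability, $\nabla\mathcal R(z;H_s)$ is diagonal with entries bounded by $n^{-0.22}W_j^2$.
\end{lemma}

Assuming the lemma, we finish the proof of Proposition \ref{prop:main}. Apply \eqref{eq:ito} to $\int h\Phi_s$ on $[0,s_1]$. By part (i) and Lemma \ref{lem:tame}, it only remains to bound the variance of $\int h(z)\Phi_{s_1}(z;H_{s_1})\dd^2z$. We split it according to part (ii).

The term $c_1\Tr G_\zeta$ is covered by Proposition \ref{prop:low}. For the remainder, use \eqref{eq:P1} and the bound for the kernel $W_j^2$ in the proof of Lemma \ref{lem:tame}. Since $\vartheta\le2$ at $s=s_1$,
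\[\Big\|\Big(\int h\mathcal R\dd^2z\Big)^\circ\Big\|_2\le Cn^{-0.22}s_1^{-1}n^{-3/10}\|h\|_{L^2}=Cn^{-0.01}\|h\|_{L^2}.\]

We are left with the oscillating term $p_{\bar\zeta}/p_\zeta=e^{-2i\Theta_{s_1}(\zeta)}$. Taking absolute values would lose a factor $n^{0.01}$. Let $z,z'$ satisfy $|x-x'|\ge n^{-1/6}$, and write $\zeta'=\zeta(z')$. We claim that
\begin{equation}\label{eq:decor}
\big|\E\exp\big(2i\Theta_{s_1}(\zeta)-2i\Theta_{s_1}(\zeta')\big)\big|\le Cn^{-1/9}.
\end{equation}
Apply Lemma \ref{lem:phase} to both points, with $\sigma=s_1$ and $\sigma'=n^{-1/3}$. The errors are $O(n^{-1/9})$. We obtain martingales $M,M'$ and constants $q,q'\ge\frac14\log(\sigma'/\sigma)-C$. Each eigenvalue is at distance at least $|x-x'|/3$ from one of the two characteristics. Hence
\[\frac1n\Tr(\Im G_{z_s}\Im G_{z_s'})\le\frac{Cs}{|x-x'|^2}\big(\Im g_s(z_s)+\Im g_s(z_s')\big).\]
Together with $\|\K_s\|\le Cs$, this shows that the mutual bracket of $M$ and $M'$ is $O(n^{-1/3})$ in $L^1$. Now apply \eqref{eq:mclt} to $2(M-M')$, taking for $Z$ the exponential at time $\sigma'$. The left side of \eqref{eq:decor} is at most $e^{-2(q+q')}+Cn^{-1/9}$, which proves the claim.

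Let $a(x)=\int|h(x+i\eta)c_2(x+i\eta)|\dd\eta$. Then $\|a\|^2_{L^2}\le Cs_1^{-2}n^{-1}\|h\|_{L^2}^2=Cn^{0.02}\|h\|_{L^2}^2$. By \eqref{eq:decor},
\begin{align*}
\E\Big|\int hc_2e^{-2i\Theta_{s_1}(\zeta)}\dd^2z\Big|^2&\le C\iint a(x)a(x')\big(n^{-1/9}+\mathbf 1_{|x-x'|\le n^{-1/6}}\big)\dd x\dd x'\\
&\le Cn^{0.02-1/9}\|h\|^2_{L^2}.
\end{align*}
This proves Proposition \ref{prop:main}, and with it Theorem \ref{thm1}. \qed

\section{Saddle point analysis of the smoothed resolvent}\label{sec:saddle}
We begin with an exact representation of $\nabla\Phi_s$, valid in both symmetry classes. Its starting point is the factorization
\[\nabla\Tr G_z=-G_z^2=(\nabla p_z)(\nabla p_z^{-1}).\]
By \eqref{eq:basis}, $r\Delta p_u=-\partial_u^2p_u$. Since $p_u$ is a polynomial in $(A,u)$, it follows that
\begin{equation}\label{eq:ferm}
\mathsf P_sp_z=\E\,p_u,\qquad u=z+i\sqrt\tau\,\xi,\quad\xi\text{ standard normal}.
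\end{equation}
Next, $p_z^{-1}$ is a constant multiple of $\int e^{-i\Tr(A-z)bb^*}\dd b$. Here $b$ ranges over $\mathbb C^n$ if $\beta=2$, and over real $n\times2$ matrices if $\beta=1$. In both cases $bb^*$ has rank at most $r$. The operator $\mathsf P_s$ multiplies the integrand by
\[e^{-r\tau\Tr(b^*b)^2/2}=\E e^{i\Tr Sb^*b},\]
where $S$ is a real symmetric $r\times r$ matrix with density proportional to $e^{-\Tr S^2/2r\tau}$. Therefore
\begin{equation}\label{eq:bos}
\mathsf P_sp_z^{-1}=\E\prod_{i=1}^rp_{v_i}^{-1/r},\qquad v_1,\dots,v_r\text{ the eigenvalues of }z+S.
\end{equation}
We use one holomorphic branch of $p_v^{-1/r}$ on $\Cp$ throughout.

For a polynomial $f$, a shift of the Gaussian variable gives
\[\mathsf P_s(fe^{-i\Tr Abb^*})=(\mathsf P_sf)(A-ir\tau bb^*)\cdot\mathsf P_se^{-i\Tr Abb^*}.\]
The entries of $\nabla p_z$ are cofactors. So they, and their averages, have degree at most $r$ in any direction of rank at most $r$. Taylor's formula now yields
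\begin{equation}\label{eq:wick}
\nabla\Phi_s=\sum_{k=0}^r\frac{(r\tau)^k}{k!}\sum_{\alpha_1,\dots,\alpha_k}\big(\partial_{E_{\alpha_1}}\cdots\partial_{E_{\alpha_k}}\nabla\mathsf P_sp_z\big)\big(\partial_{E_{\alpha_1}}\cdots\partial_{E_{\alpha_k}}\nabla\mathsf P_sp_z^{-1}\big).
\end{equation}

Insert \eqref{eq:ferm} and \eqref{eq:bos}. In the $k$th term, the first factor contains $k+1$ resolvents $G_u$, and the second contains $k+1$ resolvents $G_{v_i}$. The matrix product, and the sums \eqref{eq:basis}, always join an index of the first factor to an index of the second. Hence the two kinds of resolvent alternate in each resulting product and trace.

Write $G^{[m]}$ for any product of $m$ of these commuting resolvents. We conclude that $\nabla\Phi_s$ is a linear combination of boundedly many terms, with absolute coefficients, of the form
\begin{equation}\label{eq:terms}
\int Q\prod_{j\ge1}t_j\dd\pi,\qquad Q=\tau^{k_0}G^{[2k_0+2]},\quad t_j=\tau^{k_j}\Tr G^{[2k_j]}.
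\end{equation}
Here $k_0\ge0$, $k_j\ge1$ for $j\ge1$, $\sum_{j\ge0}k_j\le r$, and all products alternate. The complex measure $\pi$ is given by
\begin{gather*}
\mathrm d\pi=c_\beta\exp\Big(\phi(u)-\frac1r\sum_i\phi(v_i)\Big)\Big(\frac{v_r-v_1}{\sqrt\tau}\Big)^{r-1}\frac{\mathrm du}{\sqrt\tau}\prod_i\frac{\mathrm dv_i}{\sqrt\tau},\\
\phi(u)=\frac{(u-z)^2}{2\tau}+\log p_u,
\end{gather*}
where $c_\beta$ is an absolute constant and the middle factor is $1$ if $r=1$. The variable $u$ runs over a vertical line. The $v_i$ run, in increasing order, over a horizontal line in $\Cp$.

The total integrand is entire in $u$, so we may use any vertical line which avoids the spectrum of $A$. For $r=2$ it is a finite sum of products $f_1(v_1)f_2(v_2)$ of holomorphic functions, so the ordered integral is also invariant under deformation. We let the $v_i$ run over the union of the two rays $\omega+e^{7i\pi/8}\R_+$ and $\omega+e^{i\pi/8}\R_+$, with a vertex $\omega\in\Cp$ to be chosen. With the contours fixed, we may differentiate \eqref{eq:terms} in $A$ term by term.

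Now let $A=H_s$. Let $\theta=\theta(u,v)\ge1$ be the least number such that $|G_u|,|G_{v_i}|\le\theta W$ and $|u-v_i|\le\theta y$ for all $i$.

\begin{lemma}\label{lem:contour}
The contours can be chosen so that, for every $k$,
\[\int\theta^k\,|\mathrm d\pi|\le e^{C_kn\delta_x},\qquad\int\theta^k\max_i|u-v_i|\,|\mathrm d\pi|\le e^{C_kn\delta_x}\,d.\]
\end{lemma}
\begin{proof}
\emph{Case 1: $\eta+s\ge L\delta_x$.} Here $\sqrt\tau\le\eta+s$, so $y\asymp\eta+s$. Consider the convex set
\[\mathcal C=\{\zeta:\ |\Re\zeta-x|\le\tfrac L4\Im\zeta,\ \ \Im\zeta\ge4(\eta+s)/L\}.\]
We have $\tau\phi'(\zeta)=\zeta-z-sg_s(\zeta)$, and $|\tau\phi''-1|=s|g_s'|\le1/100$ on $\mathcal C$. Below height $LT/4$ this follows from $|g_s'|\le2\eps/\Im\zeta$. Above that height it follows from $|g_s'|\le(\Im\zeta)^{-2}$ and $s\le s_1$.

The map $\zeta\mapsto z+sg_s(\zeta)$ is a contraction of the disc $|\zeta-z-sw|\le\eps s$. Let $\omega$ be its fixed point, and let $y_0=\Im\omega\asymp y$. Then
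\begin{equation}\label{eq:quad}
\Big|\phi(\zeta)-\phi(\omega)-\frac{(\zeta-\omega)^2}{2\tau}\Big|\le\frac{|\zeta-\omega|^2}{200\tau},\qquad\zeta\in\mathcal C.
\end{equation}
At most $Cny$ eigenvalues lie within $2\sqrt\tau$ of $\Re\omega$. So we can take $u=u_0+it$, $t\in\R$, where $|u_0-\Re\omega|\le\sqrt\tau$ and $u_0$ is at distance at least $c\sqrt\tau/(ny)$ from the spectrum.

Since $L$ is large, $\mathcal C$ contains both rays and the points $u$ with $t\ge y_0/10$, and \eqref{eq:quad} applies to them. As $t$ decreases from $y_0/10$ to $0$, $|p_u|$ decreases, and $\Re(u-z)^2/2\tau$ increases by at most $y_0^2/200\tau$. For $t<0$ we use the identity
\begin{equation}\label{eq:reflect}
\phi(\bar u)=\overline{\phi(u)+2i\eta(u-x)/\tau}.
\end{equation}
Altogether, with $t_-=\max(-t,0)$,
\begin{equation}\label{eq:gauss}
\Re(\phi(u)-\phi(v))\le1-\frac{(|t|-y_0)^2+|v-\omega|^2}{4\tau}-\frac{2\eta t_-}\tau .
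\end{equation}

Put $\xi=1+(||t|-y_0|+\max_i|v_i-\omega|)/\sqrt\tau$. On the rays, $|G_{v_i}|\le CW$. If $|t|\ge y_0/2$, then also $|G_u|\le CW$. If $|t|\le y_0/2$, then $\xi\ge cy/\sqrt\tau$, and the choice of $u_0$ gives $|G_u|\le C(y/\sqrt\tau)^3W$, because $ny\le y^2/\tau$. In all cases $\theta\le C\xi^3$.

Moreover $|u-v_i|\le C\sqrt\tau\,\xi+Cy\mathbf 1_{t\le-y_0/2}$. On $\{t\le-y_0/2\}$, the bound \eqref{eq:gauss} supplies a factor $e^{-\eta y_0/\tau}$, and $ye^{-\eta y_0/\tau}\le C\min(y,\tau/\eta)$. Both estimates follow by integration, with constants $C_k$.

\emph{Case 2: $\eta+s<L\delta_x$.} Put $\mu=Ln\delta_x\ge\max(1,ns)$, so that $\ell\le2\sqrt{\mu\tau}$. Take $\omega=z+iC_2\sqrt{\mu\tau}$, with $C_2$ a large constant. By \eqref{eq:apriori}, on the rays we have
\[n\sqrt\tau\,|g_s(v)|\le C\sqrt\mu,\qquad\tau\Tr|G_v|^2\le C/C_2\le1/100.\]
The inequality $\log|1+a|\le\Re a+|a|^2/2$ then gives
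\[\log|p_u/p_v|\le C\sqrt{\mu/\tau}\,|u-v|+|u-v|^2/200\tau.\]
At most $C\mu$ eigenvalues lie within $2\sqrt\tau$ of $x$. Choose $\Re u$ within $\sqrt\tau$ of $x$ and at distance at least $c\sqrt\tau/\mu$ from the spectrum. On these contours,
\[\Re(u-z)^2\le2\tau-|u-z|^2,\qquad \Re(v-z)^2\ge\tfrac12|v-z|^2-C\mu\tau.\]
Hence
\[\Re(\phi(u)-\phi(v))\le C\mu-\frac{|u-z|^2+|v-z|^2}{8\tau}.\]
Finally, $\theta\le C\mu^2(1+(|u-z|+\max_i|v_i-z|)/\sqrt\tau)$. Both estimates follow, the second with $\sqrt\tau$ in place of $d$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:saddle}\,\textup{(i)}]
In this proof, $\lesssim$ means inequality up to a factor $C(\theta n\delta_x)^C$. The part of \eqref{eq:terms} which depends on $A$ is $fQ$, where
\[f=R\prod_jt_j,\qquad R=\prod_i(p_u/p_{v_i})^{1/r}:=p_u\prod_ip_{v_i}^{-1/r}.\]
By \eqref{eq:W}, \eqref{eq:S} and $s\vartheta=\ell\le y$,
\[\tau\le y^2,\qquad\tau\Tr W^2\lesssim1,\qquad\|\Sc[G^{[b]}]\|\lesssim\mathsf L\ell y^{1-b}.\]
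Thus $|Q|\lesssim W^2$ and $|t_j|\lesssim1$. We have $\nabla\log R=\frac1r\sum(u-v_i)G_uG_{v_i}$ and $|\nabla t_j|\lesssim\tau W^3$. So $\nabla f$ is diagonal, and $|\nabla f|\lesssim|R|\,yW^2$.

Consider $\partial_E(fQ)=f\partial_EQ+\langle\nabla f,E\rangle Q$. The matrix $\partial_EQ$ is a sum of terms $-\tau^{k_0}G^{[a]}EG^{[b]}$ with $a,b\ge1$ and $a+b=2k_0+3$. Therefore $\partial_E(fQ)$ has the form in (T2), with coefficients $\lesssim|R|W_iW_j(W_i+W_j)$.

For (T3), write
\[\D_s(fQ)=f\,\D_sQ+\frac rn\,\partial_{\K_s\nabla f}Q+(\D_sf)\,Q.\]
The matrix $\D_sQ$ is a sum of terms $\tau^{k_0}G^{[a]}\Sc[G^{[b]}]G^{[c]}$ with $a,b,c\ge1$ and $a+b+c=2k_0+4$. Its $j$th row has norm $\lesssim\mathsf L\ell y^{-2}W_j$, as required of $M_1$. The second term has Hilbert--Schmidt norm
\[\lesssim\frac sn\,y^{-3}\|\nabla f\|_F\lesssim|R|\,s\sqrt{\vartheta/n}\,y^{-7/2},\]
as required of $M_2$.

The scalar $\D_sf/R$ consists of terms of three kinds. Products of two first derivatives are $\lesssim\frac sny^2\Tr W^4\lesssim\ell/y$. Next, $\D_st_j$ is a sum of terms $\tau^{k_j}\Tr(G^{[a]}\Sc[G^{[b]}])$ with $a\ge2$, $b\ge1$ and $a+b=2k_j+2$, so it is $\lesssim\mathsf L\ell/y$. After multiplication by $Q$, these two kinds belong to $M_1$. Finally,
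\[|\D_s\log R|=\Big|\frac1{2r}\sum_i(u-v_i)\Tr\big(G_uG_{v_i}\Sc[G_u+G_{v_i}]\big)\Big|\lesssim\max_i|u-v_i|\,\frac{n\vartheta}y\,\mathsf L\ell,\]
and this term forms $M_3$.

Integrating with Lemma \ref{lem:contour}, we obtain (T1)--(T3) with $\Lambda=e^{Cn\delta_x}$. By Proposition \ref{prop:ll}, the event $\{n\delta_x\le n^{0.01}\}$ has overwhelming probability, and the restriction of $\Lambda$ to it is bounded in $L^4$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:saddle}\,\textup{(ii)}]
Let $s=s_1$. By \eqref{eq:mean}, the equation $\zeta=z+sm_s(\zeta)$ has a unique solution with $|\zeta-z-sw|\le2\eps s$. Put $\gamma=1-sm_s'(\zeta)$, so that $|\gamma-1|\le1/8$. By Proposition \ref{prop:ll} and Lemma \ref{lem:X}, with overwhelming probability we are in Case 1 of Lemma \ref{lem:contour}, and
\[|g_s(\zeta)-m_s(\zeta)|+s|g_s'(\zeta)-m_s'(\zeta)|\le n^{0.01}/(ns).\]
We work on this event. Then $|\omega-\zeta|\le2n^{-0.99}\ll\sqrt\tau$.

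By \eqref{eq:gauss}, up to an error $O(n^{-1}W^2)$, we may restrict \eqref{eq:terms} to the region where the $v_i$ are within $\sqrt\tau\log n$ of $\zeta$, and $u$ is within that distance of $\zeta$ or $\bar\zeta$. The neighbourhood of $\bar\zeta$ may also be dropped if $n\eta>\log^2n$. In that case we set $c_2=0$.

Let $\kappa=n^{0.01}(ns)^{-1/2}\log^3n=n^{-0.235}\log^3n$. Near $\zeta$ we have $|\phi'''|=n|g_s''|\le Cn/s^2$. So in the first neighbourhood
\[\phi(v)=\phi(\zeta)+\frac{\gamma(v-\zeta)^2}{2\tau}+O(\kappa),\qquad G_v=G_\zeta(1+O(\kappa)).\]
If $n\eta\le\log^2n$, then by \eqref{eq:reflect} the same holds near $\bar\zeta$, with $\bar\gamma$ in place of $\gamma$.

Terms of \eqref{eq:terms} with $k_0\ge1$, or with some $k_j\ge2$, carry an extra factor $\tau/y^2\le1/(ns)$. In the other terms, $Q$ equals $G_\zeta^2$ or $G_{\bar\zeta}G_\zeta$ up to a factor $1+O(\kappa)$. Each $t_j$ equals, up to $O(\kappa)$, one of the bounded deterministic numbers $sm_s'(\zeta)$ and $s\Im m_s(\zeta)/\Im\zeta$. The remaining Gaussian integrals may be extended to the full contours. Their values are then bounded and depend only on $\gamma$. We obtain bounded deterministic numbers $c_1,c_3$ such that
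\[\nabla\Phi_s=-c_1G_\zeta^2+c_3\exp\Big(\frac{(\bar\zeta-z)^2-(\zeta-z)^2}{2\tau}\Big)\frac{p_{\bar\zeta}}{p_\zeta}G_{\bar\zeta}G_\zeta+O(\kappa W^2).\]
The exponential is deterministic, and its modulus is $e^{-2\eta\Im\zeta/\tau}\le e^{-\rho n\eta}$. Since
\[\nabla(p_{\bar\zeta}/p_\zeta)=(\bar\zeta-\zeta)(p_{\bar\zeta}/p_\zeta)G_{\bar\zeta}G_\zeta\]
and $|\bar\zeta-\zeta|\ge\rho s$, the claim follows.
\end{proof}

\section{CLT for $H^{1/2}$: mesoscopic and global statistics}

\begin{proof}[Proof of Theorem \ref{thm2}\,\textup{(a)}]
The rescaling does not increase the $H^{1/2}$ norm. So by Theorem \ref{thm1} we may take $\varphi$ smooth. As in \eqref{eq:rep}, $\varphi=\psi_h$, where
\[\psi_h(a)=\Re\int_{\Cp}\frac{h(\zeta)}{a-\zeta}\dd^2\zeta\]
and $h$ is bounded with bounded support. The rescaled test function corresponds to $\eta_n^{-1}h((z-x_0)/\eta_n)$, which has the same $L^2$ norm as $h$. By Plancherel's theorem, $[\psi_h]_{1/2}\le C\|h\|_{L^2}$. Proposition \ref{prop:main} therefore reduces the claim to functions $\psi=\psi_h$ with $h$ compactly supported in $\Cp$.

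The statistic is now $\eta_n\Re\int h(\zeta)X_0\dd^2\zeta$, where $X_s$ belongs to the mean characteristic started at $(0,x_0+\eta_n\zeta)$. Proposition \ref{prop:ll} holds for arbitrarily large $L$ and arbitrarily small $\eps$. With \eqref{eq:apriori}, it shows that
\begin{equation}\label{eq:flat}
g_{\eta_nt}(x_0+\eta_n\zeta)\to w\quad\text{in every }L^p,
\end{equation}
locally uniformly in $(t,\zeta)\in[0,\infty)\times\Cp$. Thus $z_{\eta_nt}=x_0+\eta_n(\zeta+tw+o(1))$, and $\eta_ng'\to0$ at this point.

Multiply \eqref{eq:X} by $\eta_n$ and substitute $s=\eta_nt$. By Lemma \ref{lem:X} and \eqref{eq:Dpoint}, the terms with $X_T$, $g''$ and $\D_s$ are $O(\eta_n^{1/3}+(n\eta_n)^{-1})$ in $L^2$. The integrand $\eta_n^2\|g'X\|_2$ tends to $0$ and is bounded by $C(1+t)^{-2}$. So only the stochastic integral survives.

Let $a_j$ be the eigenvalues of $(H_{\eta_nt}-x_0)/\eta_n$. By \eqref{eq:flat}, their counting measure divided by $n\eta_n$ converges to $\frac\rho\pi\dd a$, and \eqref{eq:apriori} controls its tails. The bracket of the stochastic integral is
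\[r\int_0^{T/\eta_n}\frac{1+O(\eta_nt)}{n\eta_n}\sum_j\Big(\Re\int\frac{h(\zeta)\dd^2\zeta}{(a_j-(z_{\eta_nt}-x_0)/\eta_n)^2}\Big)^2\dd t.\]
The integrand has $L^2(\Pb)$ norm at most $C(1+t)^{-3}$. Also
\[\Re\int\frac{h(\zeta)}{(a-\zeta-tw)^2}\dd^2\zeta=-(P_{t\rho}*\psi')(a-t\Re w).\]
Hence the bracket converges in $L^1$ to
\[\frac{r\rho}\pi\int_0^\infty\|P_{t\rho}*\psi'\|_{L^2}^2\dd t=\frac{[\psi]^2_{1/2}}{2\beta\pi^2}.\]
We conclude by \eqref{eq:mclt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}\,\textup{(b)}]
Let $\eta=2C_1/n$ and $\delta=\max(\eta,\delta_{x_0})$. We have
\[\pi\,\#\{j:\lambda_j<x_0\}+\Theta_0(x_0+i\eta)=-\sum_j\arctan\frac\eta{\lambda_j-x_0},\qquad\Big|\arctan\frac\eta t-\frac{\eta t}{t^2+\delta^2}\Big|\le\frac{C\delta^2}{t^2+\delta^2}.\]
So the sum is at most $Cn\delta|g_0(x_0+i\delta)|\le Cn\delta$ in absolute value, and it is bounded in $L^2$.

Apply Lemma \ref{lem:phase} with $\sigma=0$ and $\sigma'=T$, and use \eqref{eq:P1} at time $T$. The centred count equals $-M/\pi$ up to an error bounded in $L^2$. Moreover $\|[M]-q\|_1\le C$, and $|\beta q/\log n-1|\le8\eps/\rho+o(1)$. Apply \eqref{eq:mclt} to multiples of $M/\sqrt{\log n}$, and recall that $\E M^2=\E[M]$. Letting $n\to\infty$ and then $\eps\to0$ proves both statements.
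\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
(a) Let $\varphi_k$ be mollifications of $\varphi$. By Theorem \ref{thm1} for the $H^{1/2}$ part, and by (H2) for the $C^1$ part,
\[\sup_n\|\N_n^\circ[\varphi-\varphi_k]\|_2\to0\qquad(k\to\infty).\]
So the normal limit laws of $\N_n^\circ[\varphi_k]$ form a Cauchy sequence in the quadratic Wasserstein distance, and $\N_n^\circ[\varphi]$ converges to their limit.

(b) We use the following theorem of \cite{GM}. Under the stated assumptions, for every polynomial $\psi$ there is a number $\nu(\psi)$ such that $\Tr\psi(X_1)-n\nu(\psi)$ has a centred normal limit.

Fix a large $M$ and $\chi\in C_c^\infty(\R)$ with $\chi(x)=x$ on $[-M,M]$. Define a truncated model by replacing $P(X_1,\dots,X_k)$ with $P(\chi(X_1),\dots,\chi(X_k))$. Write $\chi(X)$ as a Fourier integral of unitaries, and use Duhamel's formula. This shows that the Hessian of the truncated term $\Tr P$ is bounded independently of $n$. For small $t$, the potential $\mathcal V$ of the truncated model therefore has Hessian between $1/2$ and $2$. The original potential has Hessian at least $1/2$.

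In both models, $\E X_i$ is a multiple of the identity, by conjugation invariance. Integration by parts gives $\E\langle X,\nabla\mathcal V\rangle=kn$. By convexity, $\E\|X_i\|_F^2\le Cn$, and so $\|\E X_i\|\le C$. Gaussian concentration and a net on the unit sphere give $\|X_i-\E X_i\|\le C$ with probability at least $1-2e^{-n}$. These constants do not depend on $M$. For $M$ large, the two densities are thus proportional on an event of probability $1-O(e^{-n})$ under each. So the two laws are $O(e^{-n})$-close in total variation.

In the truncated model, the marginal potential of $X_1$ again has Hessian between $1/2$ and $2$. The lower bound is Pr\'ekopa's theorem, and the upper bound follows by differentiation. So (H1) and (H2) hold. The theorem of \cite{GM} and the norm bound give (H3). They also give the CLT for functions which are polynomial on $[-M,M]$ and constant on either side. By (H2) and polynomial approximation in $C^1[-M,M]$, the CLT holds on $C_c^\infty(\R)$. Hence (a) applies to the truncated model.

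Finally, the proof of \eqref{eq:crude} gives $\|\N_n[\varphi]\|_2\le n^C\|\varphi\|_{L^2}$ in both models. The two means of $\N_n[\varphi]$ therefore differ by $o(1)$, and the CLT passes to the original model.
\end{proof}

\end{document}
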